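\documentclass[10pt]{amsart}
\usepackage{amssymb}

\title[Uniform boundedness of periodic subvarieties]{Uniform bounds on periodic subvarieties and post-critical loci for endomorphisms of $\PP^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Per}{\operatorname{Per}^{+}}
\newcommand{\homspace}{\operatorname{Hom}^{N}_{d}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
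\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\begin{abstract}
Let $f:\PP^N\to\PP^N$ be a morphism of degree $d$, with $N, d\geq 2$. We prove that if $f$ is not post-critically finite (PCF), then its proper periodic subvarieties of positive dimension are either Zariski dense, or have a union whose degree is bounded in terms of $N$ and $d$ alone. In the first case $f$ preserves a covering family of subvarieties of bounded degree. In the second, the analogue of the Morton--Silverman conjecture holds for preperiodic hypersurfaces, with a polynomial bound. For PCF maps preserving no such family, we bound the degree of the post-critical locus. The same bounds hold in every large characteristic. Consequently these PCF maps lift to characteristic $0$, and a map over a number field which is not PCF, and preserves no such family, has PCF reduction at only finitely many primes.
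\end{abstract}
\maketitle

\section{Introduction}

A rational function of one variable has infinitely many periodic points, and it is not hard to arrange for its critical points to land on them. In several variables the critical locus is a hypersurface, and periodic hypersurfaces are scarce. The purpose of this paper is to show that this scarcity is uniform.

Let $N\geq 2$, and let $f:\PP^N\to\PP^N$ be a morphism of degree $d\geq 2$ over an algebraically closed field in which $d$ is invertible. Subvarieties will be closed and irreducible, and the degree of a closed set is the sum of the degrees of its components. A subvariety $V$ is \emph{periodic} if $f^j(V)=V$ for some $j\geq 1$, and \emph{preperiodic} if one of its images is periodic. We write $\Per(f)$ for the union of the periodic subvarieties with $0<\dim V<N$. The map $f$ is \emph{post-critically finite} (PCF) if every component of its critical locus $C_f$ is preperiodic, in which case the post-critical locus $P_f=\bigcup_{j\geq 1}f^j(C_f)$ is a hypersurface.

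There is one evident source of periodic subvarieties. We will say that $f$ is \emph{fibred in degree $\delta$} if, for some $0<n<N$, every point of $\PP^N$ lies on an $n$-dimensional subvariety $V$ with $\deg f^j(V)\leq \delta$ for all $j\geq 0$. We call $f$ \emph{fibred} if this holds for some $\delta$. Products, skew products, and symmetric powers are all fibred. Our first result says that in the absence of this structure there is a bound which does not depend on $f$.

\begin{theorem}\label{th:periodic}
For all $N, d\geq 2$ there is a constant $B=B(N, d)$ with the following property. Let $k$ be an algebraically closed field of characteristic $0$ or $p>B$, and let $f:\PP^N_k\to\PP^N_k$ be a morphism of degree $d$ which is not PCF. Then exactly one of the following holds.
\begin{enumerate}
\item The map $f$ is fibred in degree $B$, and $\Per(f)$ is Zariski dense.
\item The set $\Per(f)$ is a proper closed subset of degree at most $B$. Moreover, for every $\delta\geq 1$ there are at most $(2\delta)^B$ preperiodic irreducible hypersurfaces of degree at most $\delta$.
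\end{enumerate}
\end{theorem}

No restriction is placed on the degrees or periods of the subvarieties making up $\Per(f)$. When $N=2$, for instance, a map which is not PCF either has infinitely many periodic curves, or has at most $B$ of them, each of degree and period at most $B$. The last assertion of the theorem is the counterpart for hypersurfaces of the uniform boundedness conjecture of Morton and Silverman~\cite{ms}, with the degree of a hypersurface in place of the degree of a number field.

For PCF maps we bound the post-critical locus itself.

\begin{theorem}\label{th:pcf}
The constant $B$ may be chosen so that every PCF morphism $f:\PP^N_k\to\PP^N_k$ of degree $d$, in characteristic $0$ or $p>B$, is either fibred in degree $B$ or satisfies $\deg P_f\leq B$.
\end{theorem}

Ingram~\cite{ingram} described the PCF locus as a countable union of closed subschemes, one for each critical orbit relation, and proved that for monic polynomial maps these are zero-dimensional in characteristic $0$ or $p>d$. Theorem~\ref{th:pcf} says that away from the fibred maps finitely many relations account for everything, so that one can tell whether such a map is PCF from a bounded number of images of $C_f$. An example from \cite{ingram} shows that fibred maps have to be set aside. The map
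\begin{equation}\label{eq:example}f(x, y)=(x^2, y^2+cx)\end{equation}
acts on the conics $y^2=w^2x$ through $w\mapsto w^2+c$, and so has arbitrarily long finite critical orbits as $c$ varies.

Because the bounds do not depend on the characteristic, they have arithmetic consequences. The first resembles Deuring's lifting theorem.

\begin{corollary}\label{cor:lifting}
If $p$ is large enough in terms of $N$ and $d$, then every PCF morphism $\PP^N\to\PP^N$ of degree $d$ in characteristic $p$ which is not fibred is a specialization of a PCF morphism in characteristic $0$.
\end{corollary}

Over $\overline{\FF}_p$, every separable rational function of one variable is PCF, as is every map \eqref{eq:example} when $p$ is odd. For other maps the situation is the opposite.

\begin{corollary}\label{cor:primes}
Let $f:\PP^N\to\PP^N$ be defined over a number field, and be neither fibred nor PCF. Then for all but finitely many primes $\mathfrak{p}$, the reduction $f_{\mathfrak{p}}$ is not PCF, and $\Per(f_{\mathfrak{p}})$ is the reduction of $\Per(f)$. A hypersurface which is preperiodic modulo infinitely many primes is preperiodic.
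\end{corollary}

All of these follow from a statement about a single family. Below, a \emph{specialization} of a ring is a homomorphism $s$ to an algebraically closed field, and a subscript $s$ denotes the corresponding fibre.

\begin{theorem}\label{th:families}
Let $A$ be a finitely generated domain of characteristic $0$, and let $f:\PP^N_A\to\PP^N_A$ be a morphism of degree $d$ whose geometric generic fibre is neither fibred nor PCF. For every $\epsilon>0$ there are a non-zero $a\in A$, a closed set $W\subseteq\PP^N_A$, and a constant $c$, such that the following hold for every specialization $s$ with $s(a)\neq 0$.
\begin{enumerate}
\item We have $\Per(f_s)=W_s\neq\PP^N$.
\item If $V$ is a subvariety of dimension $0<n<N$, if $\ell\geq c(1+\log\deg V)$, and if $f_s^\ell(V)\not\subseteq W_s$, then
\[\deg f_s^\ell(V)\geq d^{(n-\epsilon)\ell}\deg V.\]
\end{enumerate}
\end{theorem}

Since $\deg f^\ell(V)\leq d^{n\ell}\deg V$ always holds, this is the fastest possible rate of growth.

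Earlier work in this direction mostly concerns general members of a parameter space. Fakhruddin~\cite{fak2} proved that a very general endomorphism has $\Per(f)=\emptyset$. Ingram, Ramadas, and Silverman~\cite{irs} showed, for $d\geq 3$, that PCF maps of tail length at most two are not Zariski dense, and Gauthier, Taflin, and Vigny~\cite{gtv} proved non-density for all PCF maps over $\CC$. The closest result to ours is that of Gauthier and Taflin~\cite{gt}. For each fixed $\delta$, they confine the preperiodic subvarieties of degree at most $\delta$ and positive dimension, for a general complex endomorphism, to a hypersurface of bounded degree, and show that there are none if $N=2$. They treat special subvarieties in the sense of the dynamical Manin--Mumford conjecture as well, which we do not. Xie~\cite{xie} and Zhong~\cite{zhong} have finiteness theorems for periodic curves of regular polynomial endomorphisms of $\AA^2$, while DeMarco and Mavraki~\cite{dm} and Pakovich~\cite{pakovich} have uniform bounds on periods for split maps. Our results apply to every map, to all degrees at once, and in large positive characteristic. The non-density theorem of \cite{gtv} follows from Theorem~\ref{th:pcf} and \cite{fak2}, since both alternatives in that theorem are closed conditions which force $\Per(f)\neq\emptyset$.

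The proof does not use equidistribution or bifurcation theory. If the degrees of the $f^j(V)$ grow slowly, then $f$ often has degree greater than one on them, and this yields curves of large degree and relatively small genus on fibre products of an iterate of $f$. A theorem of Demailly~\cite{demailly} says that such a curve either satisfies a fixed differential equation, or meets certain ramification divisors only rarely. This is in the spirit of Bogomolov's bound for curves on surfaces of general type~\cite{bogomolov}. The dynamics rules out the differential equation, and a critical hypersurface with infinite orbit turns the other possibility into a unit equation with no suitable solutions. Units on towers of preimages also appear, for a different purpose, in the work of Sun and Zhao~\cite{sz}.

We do not obtain an explicit value of $B$. Also, since the argument needs an infinite critical orbit in the generic member of a family, it does not bound $\Per(f)$ for the PCF maps of Theorem~\ref{th:pcf}. We expect that these are no exception.

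\begin{conjecture}
Theorem~\ref{th:periodic} holds for PCF maps as well.
\end{conjecture}

Section~\ref{sec:spaces} collects the properties of fibred maps that we need. In Section~\ref{sec:jets} we show that a map which is neither fibred nor PCF preserves no differential equation, and in Section~\ref{sec:products} we construct the unit equation. Section~\ref{sec:growth} contains the main estimate, and the results above are deduced from it in Section~\ref{sec:uniform}.

\section{The space $\homspace$}\label{sec:spaces}

We write $\homspace$ for the scheme of finite type over $\ZZ[\frac1d]$ parametrizing morphisms $\PP^N\to\PP^N$ of degree $d$, and $H$ for the hyperplane class or its pull-back. For Chow varieties we refer to \cite[Chapter~I]{kollar}.

\begin{lemma}\label{lem:closed}
Let $\delta\geq 1$.
\begin{enumerate}
\item The maps which are fibred in degree $\delta$ are the geometric points of a closed subset of $\homspace$. In the definition, it is enough that the subvarieties $V$ have Zariski dense union.
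\item The PCF maps with $\deg P_f\leq\delta$ are the geometric points of a closed subset of $\homspace$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $n$, and let $\Ccal$ be the projective scheme of Chow forms of non-zero effective $n$-cycles of degree at most $\delta$. Write $|Z|$ for the support of a cycle. The condition $f(|Z|)\subseteq |Z'|$ is closed in $(f, Z, Z')$. Since $\Ccal$ is proper, the set of pairs $(f, Z_0)$ for which there exist $Z_1, ..., Z_j\in\Ccal$ with $f(|Z_i|)\subseteq|Z_{i+1}|$ for all $i<j$ is closed. The intersection $\Ccal_\infty$ of these sets consists of the pairs $(f, Z)$ with $\deg f^j(|Z|)\leq\delta$ for all $j$. The supports of the cycles in $\Ccal_\infty$ sweep out a closed subset of $\homspace\times\PP^N$, and it is a closed condition on $f$ that the fibre of this subset be all of $\PP^N$. This proves (1).

For (2), the condition is that there be a hypersurface $Z$ of degree at most $\delta$ with $f(Z\cup C_f)\subseteq Z$, which is closed for the same reason.
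\end{proof}

In particular, neither property is affected by extending the ground field. The next lemma uses the familiar fact that a polarized map induces a polarized map on an invariant family of cycles.

\begin{lemma}\label{lem:dense}
If $f$ is fibred, then $\Per(f)$ is Zariski dense.
\end{lemma}

\begin{proof}
In the fibre of $\Ccal_\infty$ over $f$, take the closure of the set of reduced, irreducible cycles. Among those of its components whose members cover $\PP^N$, consider the ones of largest dimension. The finite-to-one map $V\mapsto f(V)$ sends each of these dominantly to another, and so one of them is preserved by an iterate $f^q$. Let $T$ be its normalization and $\phi:T\dashrightarrow T$ the induced map. The closure of the graph of $\phi$ lies in the set $f^q(|Z|)=|Z'|$, which is finite over $T$, so $\phi$ is a morphism.

A general member and its image have the same degree, so $f^q_*Z=d^{nq}\phi(Z)$. The degree of the Chow polarization $L$ on a curve in $T$ is the degree of $H^{n+1}$ on the total space of the family over that curve. Hence $\phi^*L$ is numerically equivalent to $d^{(n+1)q-nq}L=d^qL$. A dominant endomorphism of a projective variety with $\phi^*L-L$ ample has a dense set of periodic points \cite[Theorem~5.1]{fak1}, and the components of the corresponding cycles are periodic for $f$.
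\end{proof}

We will recognize fibred maps by means of the following criterion.

\begin{lemma}\label{lem:subfield}
Let $k$ have characteristic $0$. Let $L$ be a finite extension of $k(\PP^N)$, and let $\sigma:L\to L$ extend $(f^q)^*$ for some $q\geq 1$. If there is a field $k\subseteq L_0\subseteq L$ with $\sigma(L_0)\subseteq L_0$ and $0<\operatorname{trdeg}_kL_0<N$, then $f$ is fibred.
\end{lemma}

\begin{proof}
We may assume that $k$ is uncountable. Choose a smooth morphism $Y\to T$ inducing $L_0\subseteq L$, with $Y$ \'etale over $\PP^N$, and let $g:Y\dashrightarrow Y$ correspond to $\sigma$. For $y\in Y$, take the component through $y$ of the fibre of $Y\to T$, and let $V_y$ be the closure of its image in $\PP^N$. The $V_y$ have bounded degree. For very general $y$, the map $g$ is defined and \'etale along the whole orbit of $y$, and then $f^{qj}(V_y)=V_{g^j(y)}$ for all $j$. So all images of $V_y$ have degree bounded independently of $y$, and Lemma~\ref{lem:closed} applies.
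\end{proof}

\section{Jets}\label{sec:jets}

In this section and the next, $k$ is a countable algebraically closed field of characteristic $0$, and $f$ is a morphism over $k$ which is \emph{neither fibred nor PCF}. For the first three lemmas we embed $k$ in $\CC$ and work there. The infinite critical orbit is used as follows.

\begin{lemma}\label{lem:germ}
For any dense open set $U\subseteq\PP^N$ there are an iterate $\phi$ of $f$ and an irreducible hypersurface $D$ such that $D$ and $\phi(D)$ both meet $U$, and such that
\begin{equation}\label{eq:germ}\phi(z_1, ..., z_N)=(z_1^e, z_2, ..., z_N),\qquad e\geq 2,\end{equation}
in suitable local coordinates at a general point $x\in D$ and at $\phi(x)$.
\end{lemma}

\begin{proof}
Let $C$ be a component of $C_f$ which is not preperiodic. The $f^j(C)$ are distinct, and no two of the sets $f^{-j}(C)$ share a component. For large $j$ we may therefore take $D$ to be any component of $f^{-j}(C)$, and $\phi=f^{2j}$. This map is ramified along $D$, and \eqref{eq:germ} is its usual local form at a general point.
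\end{proof}

A \emph{web} is a non-empty finite set of subspaces of $T_x\PP^N$, of a fixed dimension strictly between $0$ and $N$, depending algebraically on a general point $x$. It is \emph{invariant} if $Df$ carries the set at $x$ to the set at $f(x)$. Invariant foliations and webs on surfaces were classified by Favre and Pereira~\cite{fp}.

\begin{lemma}\label{lem:webs}
The map $f$ has no invariant web.
\end{lemma}

\begin{proof}
We use two known results. The Darboux--Jouanolou theorem says that if finitely many vector fields on an affine variety are all tangent to infinitely many irreducible hypersurfaces, then they annihilate a common non-constant rational function \cite[Theorem~6.1]{bllm}. The theorem of Bogomolov--McQuillan and Campana--P\u{a}un says that a foliation on a projective manifold whose Harder--Narasimhan slopes are all positive has algebraic leaves \cite{bm}, \cite[Theorem~1.1]{cp}.

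Suppose that there is an invariant web. Over a dense open set $U$, the pairs consisting of a point and one of its subspaces form a finite \'etale cover $U'\to U$, with a tautological distribution. The map $f$ lifts rationally to $U'$ and permutes its components. If infinitely many hypersurfaces of some component were tangent to the distribution, then the functions annihilated by the distribution would form a field $L_0$ as in Lemma~\ref{lem:subfield}. So after shrinking $U$ there are no tangent hypersurfaces.

Let $\Dcal\subseteq TU$ be the intersection of the local branches $\Dcal_i$ of the web. The Lie bracket induces a bilinear map $\beta:\Dcal\times\Dcal\to TU/\Dcal$, whose kernel $\Fcal=\{v\in\Dcal:\beta(v, \cdot)=0\}$ is closed under brackets by the Jacobi identity. Shrink $U$ so that $\Dcal$ and $\Fcal$ have constant rank, possibly zero. Both are invariant.

Take $\phi$, $D$, and $x$ from Lemma~\ref{lem:germ}. By continuity, $D_x\phi$ maps each branch $\Dcal_i$ at $x$ into a branch $\Dcal_i'$ at $\phi(x)$, and is compatible with $\beta$. The image of $D_x\phi$ is the tangent hyperplane to $\phi(D)$, which does not contain $\Dcal_i'$. So the induced map $T_x/\Dcal_i\to T_{\phi(x)}/\Dcal_i'$ is surjective, hence injective. It follows that the line $\ker D_x\phi$ lies in $\Dcal$, and that $D_x\phi$ is injective on $T_x/\Dcal$. For $v\in\ker D_x\phi$ we have
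\[D_x\phi\,\beta(v, w)=\beta(D_x\phi\, v, D_x\phi\, w)=0,\]
and so $v\in\Fcal$.

Thus $\Fcal$ is non-zero. Extend it to a saturated subsheaf of $T\PP^N$. The determinant of $D\phi:\Fcal\to\phi^*\Fcal$ vanishes along $D$, so $\deg\Fcal<\deg\phi^*\Fcal$, which gives $\deg\Fcal>0$. Let $\Fcal_+\neq 0$ be the largest term of the Harder--Narasimhan filtration of $\Fcal$ with all slopes positive. Semistability is preserved by exterior powers and finite pull-backs in characteristic $0$. Hence the maps
\[\textstyle\bigwedge^2\Fcal_+\to\Fcal/\Fcal_+\qquad\text{and}\qquad\Fcal_+\to f^*(\Fcal/\Fcal_+),\]
induced by the bracket and by $Df$, go from sheaves with positive slopes to sheaves with non-positive slopes, and must vanish. So $\Fcal_+$ is an invariant foliation with algebraic leaves. Its field of first integrals contradicts Lemma~\ref{lem:subfield}.
\end{proof}

For $1\leq n\leq N$ and $r\geq 1$, let $J^n_r(Y)$ be the variety of $r$-jets of maps $(\AA^n, 0)\to Y$, and write $J^n_r=J^n_r(\PP^N)$. This is irreducible, and $f$ acts on it as a morphism. A jet is \emph{immersive} if its linear part is injective. The next lemma amounts to saying that the Galois groupoid of $f$, in the sense of Malgrange~\cite{malgrange}, is as large as possible; see Casale~\cite{casale} for the case $N=1$. Its first step is the standard torsor construction of difference Galois theory~\cite{vdps}.

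\begin{lemma}\label{lem:transitive}
If $Z\subseteq J^n_r$ is closed, $f(Z)\subseteq Z$, and the immersive jets in $Z$ have a dense set of base points, then $Z=J^n_r$.
\end{lemma}

\begin{proof}
Call the immersive elements of $J^N_r$ \emph{frames}. They form a principal bundle over $\PP^N$ for the group $\GG_r$ of $r$-jets of automorphisms of $(\AA^N, 0)$, and they map onto the immersive elements of $J^n_r$ by restriction. It suffices to consider a closed set $Z$ of frames which dominates $\PP^N$ and is mapped into itself by $f$ away from $C_f$, and to show that it contains all frames. We may take $r\geq 2$, and $Z$ minimal with these properties.

Let $G=\{g\in\GG_r:Zg=Z\}$. Choose a point $x_0$ whose orbit is Zariski dense and avoids $C_f$. A typical point for the equilibrium measure will do, since that measure is ergodic and gives no mass to proper subvarieties \cite{ds}. If $\xi$ and $\xi g$ are frames in $Z$ over $x_0$, then $Z\cap Zg$ contains the orbit of $\xi g$, and minimality gives $Zg=Z$. The same applies at every point in the orbit of $x_0$. So the fibres of $Z$ are single $G$-orbits over a dense constructible set, and $Z$ is a principal $G$-bundle over a dense open set $U$. We must show that $G=\GG_r$. Write $G_1$ and $G_2$ for its images in $\GG_1=\GL_N$ and $\GG_2$. Take $\phi$ and $x$ from Lemma~\ref{lem:germ}, and choose holomorphic sections of $Z$ near $x$ and $\phi(x)$.

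\emph{First order.} By Lemma~\ref{lem:webs}, $G_1$ has no finite orbit of non-zero proper subspaces. So $G_1$ is reductive, and $\CC^N$ is isotypic under its identity component. In the chosen frames, $D\phi$ along the $z_1$-axis is an element of $G_1(\CC(\!(z_1)\!))$ with elementary divisors $z_1^{e-1}, 1, ..., 1$. By Iwahori's theorem \cite[Chapter~2, \S1]{git}, it differs from a cocharacter of $G_1$ by left and right factors in $G_1(\CC[\![z_1]\!])$. This cocharacter has weights $e-1, 0, ..., 0$, so the Lie algebra $\mathfrak{g}$ of $G_1$ contains a projection $v\otimes v^*$ of rank one. The isotypic $\mathfrak{g}$-module $\CC^N$ is therefore irreducible.

Decomposing $\mathfrak{g}$ under the adjoint action of this projection, we see that $v$ and $\{w\in\ker v^*:w\otimes v^*\in\mathfrak{g}\}$ span a $\mathfrak{g}$-submodule. So $\mathfrak{g}$ contains every $w\otimes v^*$, and dually every $v\otimes w^*$. These generate $\mathfrak{gl}_N$, whence $G_1=\GL_N$.

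\emph{Second order.} Levi subgroups are conjugate, so after replacing $Z$ and its sections by translates we have $G_2=\GL_N\ltimes\mathfrak{u}$, where $\mathfrak{u}$ is a submodule of the space of tensors $\Theta^a_{bc}$ symmetric in $b$ and $c$. This space is the sum of two non-isomorphic irreducible modules: the trace-free tensors, and those of the form $\delta^a_b\theta_c+\delta^a_c\theta_b$. If $G_2\neq\GG_2$, then one of the identities
\begin{equation}\label{eq:trace}\textstyle\sum_a\Theta^a_{a1}=0\qquad\text{or}\qquad\Theta^1_{11}=2\Theta^2_{21}\end{equation}
holds on all of $\mathfrak{u}$.

A section of $Z$ defines a torsion-free connection, namely the one whose Christoffel symbols vanish at each point in the frame given there. Two sections define connections whose difference takes values in $\mathfrak{u}$. Let $\nabla$ and $\nabla'$ be the connections near $x$ and $\phi(x)$, with holomorphic Christoffel symbols $\Gamma$ and $\Gamma'$ in the coordinates of \eqref{eq:germ}. Then $\Theta=\phi^*\nabla'-\nabla$ takes values in $\mathfrak{u}$ where $z_1\neq 0$. But
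\[\Theta^a_{bc}=\frac{\partial_b\partial_c\phi_a+(\Gamma'^{\,a}_{bc}\circ\phi)\,\partial_b\phi_b\,\partial_c\phi_c}{\partial_a\phi_a}-\Gamma^a_{bc},\]
so $\Theta^1_{11}$ has polar part $(e-1)/z_1$, while $\Theta^a_{a1}$ is holomorphic for $a\geq 2$. This contradicts both identities in \eqref{eq:trace}, and so $G_2=\GG_2$.

\emph{Higher order.} Filter the Lie algebra of $G$ by order of vanishing. The associated graded algebra contains all linear and quadratic vector fields. The homogeneous vector fields of degree $j+2$ form the sum of two non-isomorphic irreducible $\GL_N$-modules, one being the kernel of the divergence. For $j\geq 1$ we have
\[[z_1^2\partial_2, z_1^jz_2\partial_2]=z_1^{j+2}\partial_2,\qquad [z_1^2\partial_2, z_1^jz_2\partial_1]=z_1^{j+2}\partial_1-2z_1^{j+1}z_2\partial_2,\]
with divergences $0$ and $jz_1^{j+1}$. By induction the graded algebra contains all fields of degree $1, ..., r$, and so $G=\GG_r$.
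\end{proof}

We need this in a form which involves only finitely many iterates, and hence survives specialization. Call $W\subseteq\PP^N$ \emph{stable} if it is a proper closed subset with $f(W)\subseteq W$. The argument below is that used for invariant measures on Noetherian spaces by Gignac~\cite{gignac}; see also \cite{bgt}.

\begin{lemma}\label{lem:window}
Let $Z\subsetneq J^n_r$ be closed and defined over $k$, and let $\eta>0$. There are an integer $R\geq 1$ and a stable set $W$ over $k$ with the following property. If the jets $\xi, f(\xi), ..., f^{R-1}(\xi)$ are all immersive, and the last is based outside $W$, then at most $\eta R$ of them lie in $Z$.
\end{lemma}

\begin{proof}
As $k$ is countable, there are stable sets $W_1\subseteq W_2\subseteq\cdots$ such that every stable set lies in one of them. If the lemma fails, there is for each $R$ a counterexample $\xi_R\in J^n_r(k)$ with $W=W_R$. Along a subsequence, the limit
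\[\mu(T)=\lim_R \frac1R\#\{0\leq j<R:f^j(\xi_R)\in T\}\]
exists for every closed $T\subseteq J^n_r$ over $k$. It satisfies inclusion--exclusion, and $\mu(\overline{f(T)})\geq\mu(T)$. It vanishes if $T$ contains no immersive jet, or lies over a stable set.

Since $\mu(Z)\geq\eta$, there is an irreducible $T\neq J^n_r$ with $\mu(T)>0$, and we take one of least dimension. The sets $\overline{f^j(T)}$ have mass at least $\mu(T)$, and so have the same dimension as $T$. Distinct ones meet in sets of mass zero, so there are finitely many of them. Their union is a proper closed set which $f$ maps into itself. If $T$ did not dominate $\PP^N$, this union would lie over a stable set. So $T$ dominates $\PP^N$ and its general element is immersive, contradicting Lemma~\ref{lem:transitive}.
\end{proof}

\section{Fibre products}\label{sec:products}

We keep the assumptions of Section~\ref{sec:jets}. An irreducible hypersurface is \emph{post-critical} if it is a component of $f^j(C_f)$ for some $j\geq 1$. We now show that a variety parametrizing many points in one fibre of an iterate carries a unit equation supported on ramification divisors. It is essential that the number of points needed does not depend on the iterate.

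\begin{lemma}\label{lem:units}
There is an integer $Q$, depending only on $f$, with the following property. Let $m\geq 1$, let $Y$ be a normal projective variety, and let $\pi_0, ..., \pi_Q:Y\to\PP^N$ be distinct finite surjective morphisms with $f^m\circ\pi_a$ independent of $a$. Then there are a finite set $\Mcal$ of prime divisors on $Y$, and non-constant, linearly independent functions $w_1, ..., w_q\in k(Y)$, such that:
\begin{enumerate}
\item $w_1+\cdots+w_q=1$, and all zeros and poles of these functions belong to $\Mcal$;
\item for each $M\in\Mcal$ there is an index $a$ such that $\pi_a$ is ramified along $M$ and $\pi_a(M)$ is not post-critical.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be a component of $C_f$ which is not preperiodic. Say that an irreducible hypersurface $D$ has \emph{level} $t-s$ if $f^s(D)=f^t(C)$. The level is unique when it exists. Changing our choice of $C$, we may assume that no component of $C_f$ has negative level. Then no hypersurface of level at most $0$ is post-critical.

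If $D$ has a level, let $\nu(D)$ be the ramification index of $f^s$ along $D$ for large $s$; it stabilizes because the orbit of $D$ contains each component of $C_f$ at most once. The hypersurfaces of level $0$ with $\nu>1$ form a finite set containing $C$. Let $E_0$ be their sum, with defining form $F$. Since $f$ is unramified along hypersurfaces of negative level, $E_i=(f^i)^*E_0$ is the reduced sum of the hypersurfaces of level $-i$ with $\nu>1$. The functions
\[\phi_i=\frac{F\circ f^{i+1}}{(F\circ f^i)^d},\qquad\operatorname{div}\phi_i=E_{i+1}-dE_i,\]
are thus multiplicatively independent modulo constants.

For any non-constant $\psi\in k(\PP^N)$, the functions $\psi, \psi\circ f, ..., \psi\circ f^{N-1}$ are algebraically independent. Otherwise some $\psi\circ f^t$ with $t<N$ would be algebraic over its predecessors, and the algebraic closure in $k(\PP^N)$ of the field that they generate would contradict Lemma~\ref{lem:subfield}. In particular, the relations among $\phi_0, ..., \phi_N$ are the multiples of one irreducible polynomial $P$. Let $\psi$ be the ratio of two distinct monomials occurring in $P$, evaluated at $(\phi_0, ..., \phi_N)$. It is non-constant, so each map
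\[\Psi_s=(\psi\circ f^s, ..., \psi\circ f^{s+N-1}):\PP^N\dashrightarrow\AA^N\]
is generically finite. We let $Q$ be the largest degree of $\Psi_s$ for $0\leq s\leq N(2N+1)$.

Now let $Y$ be as in the statement, and put
\[I=\{i\geq 0:\pi_a^*E_i\neq\pi_0^*E_i\text{ for some }a\}.\]
We claim that $\#I\geq N+1$. If not, then $I$ misses an interval $[s, s+2N]$ with $s\leq N(2N+1)$. For each $a$, and $s\leq i<s+2N$, we then have $\phi_i\circ\pi_a=c_i\,\phi_i\circ\pi_0$ with $c_i\in k^\times$. For $s\leq t<s+N$ the polynomial $P(c_tX_0, ..., c_{t+N}X_N)$ vanishes at $(\phi_t, ..., \phi_{t+N})$, and so is a scalar multiple of $P$. All monomials of $P$ are therefore scaled by the same factor, which gives $\Psi_s\circ\pi_a=\Psi_s\circ\pi_0$. This is impossible for $Q+1$ distinct maps $\pi_a$, and the claim follows.

Choose $N+1$ elements $i\in I$, and for each a non-zero divisor $\Delta_i=\pi_a^*E_i-\pi_0^*E_i$. Let $\Mcal$ be the set of their components. If $M$ is a component of $\Delta_i$, then all of its projections have level $-i$, since they have the same image under $f^m$. So different $\Delta_i$ share no component. If neither $\pi_a$ nor $\pi_0$ were ramified along $M$, then $f^m\circ\pi_a=f^m\circ\pi_0$ would give $\nu(\pi_a(M))=\nu(\pi_0(M))$, and $M$ would have coefficient $0$ in $\Delta_i$. This proves (2).

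Since $d^m\pi_a^*H\sim d^m\pi_0^*H$, each $d^m\Delta_i$ is the divisor of a function $u_i$. These $N+1$ functions are algebraically dependent, while no non-trivial Laurent monomial in them is constant. Take a linear relation among their monomials with as few terms as possible, and divide by one of its terms. This gives (1).
\end{proof}

\section{Degree growth in families}\label{sec:growth}

Let $A$ and $f$ be as in Theorem~\ref{th:families}, and let $k$ be an algebraic closure of the fraction field $K$ of $A$. A closed set over $K$ is specialized by taking its closure in $\PP^N_A$. This section is devoted to the following estimate.

\begin{lemma}\label{lem:crux}
For every $\epsilon>0$ there are a non-zero $a\in A$, a stable set $W$ over $K$, and a constant $c$ with the following property. Let $s(a)\neq 0$, let $V$ be a subvariety of dimension $0<n<N$ over the target of $s$, and let $\ell\geq c(1+\log\deg V)$. If $f_s^\ell(V)\not\subseteq W_s$, then fewer than $\epsilon\ell$ of the maps
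\[f_s:f_s^j(V)\to f_s^{j+1}(V),\qquad 0\leq j<\ell,\]
fail to be birational.
\end{lemma}

Suppose that this is false for some $\epsilon$. List the non-zero elements $a_1, a_2, ...$ of $A$, and choose stable sets $W_1\subseteq W_2\subseteq\cdots$ over $K$ such that every stable set over $k$ lies in one of them. For each $i$ we obtain a counterexample $(s_i, V^{(i)}, \ell_i)$ with $a=a_1\cdots a_i$, $W=W_i$, and $c=i$. We may assume that the dimension $n$ does not depend on $i$.

Extend each $s_i$ to the integral closure of $A$ in $k$. Any given non-zero element of that ring has non-zero image for all large $i$. So any finite collection of varieties, maps, and sections over $k$ can be specialized along $s_i$ for large $i$, retaining any finitely many constructible properties. We use the same symbols for the specializations. \emph{Objects over $k$, and constants, are always chosen independently of $i$, and assertions are made for large $i$.} Note that the characteristic of the target of $s_i$ is either $0$ or larger than any given constant.

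We now drop $i$ from the notation, writing $V_j=f^j(V)$ and $\delta=\deg V$, so that $\ell\to\infty$ and $\log\delta=o(\ell)$. We refer to the integers $0\leq j\leq\ell$ as \emph{times}. The \emph{upper density} of a set of times is the limit superior, as $i\to\infty$, of its size divided by $\ell$. A property holds at \emph{almost all times} if it fails on a set of upper density $0$.

Let $\tilde V_j$ be the normalization of $V_j$. Each map $\tilde V_j\to\tilde V_{j+1}$ has degree at most $d^N$, and so is separable. There is thus a dense open set $V^\circ$ of points $x\in V$ such that $f^\ell(x)\notin W_i$, and such that at every time $j$ the point $f^j(x)$ is smooth on $V_j$ and $f^j|_V$ is an immersion at $x$.

Let $\Gamma$ be the normalization of the intersection of $V$ with $n-1$ general hyperplanes. It is an irreducible curve, with maps $\tilde\gamma_j:\Gamma\to\tilde V_j$ and $\gamma_j:\Gamma\to\PP^N$ induced by $f^j$. Writing $\chi(\Gamma)=\max\{0, 2g(\Gamma)-2\}$, and $\deg\gamma$ for $\deg\gamma^*H$, we have
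\[\chi(\Gamma)\leq\delta^2\qquad\text{and}\qquad\deg\gamma_j=d^j\delta.\]
We choose the hyperplanes so that $\gamma_0$ meets $V^\circ$, and so that each $\tilde\gamma_j$ avoids the singular locus of $\tilde V_j$. For $t\leq j$, we also require that $\tilde\gamma_j$ avoid the components of codimension at least two of the branch locus of $\tilde V_{j-t}\to\tilde V_j$, and that over its generic point this map be \'etale, with fibre mapping injectively to $V_{j-t}$.

If $\pi:Y\to\PP^N$ is a morphism, a \emph{lift} of $\gamma_j$ is a map $y:\Gamma'\to Y$, from a finite separable cover $\Gamma'\to\Gamma$ of smooth projective curves, such that $\pi\circ y$ is the pull-back of $\gamma_j$. We first record that, at almost all times, no fixed differential equation is satisfied.

\begin{lemma}\label{lem:generic}
\begin{enumerate}
\item Let $Z\subsetneq J^{n'}_r$ be closed over $k$, and for each $i$ let $\xi\in J^{n'}_r(V^\circ)$ be immersive. Then $f^j(\xi)\notin Z$ at almost all times.
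\item Let $\pi:Y\to\PP^N$ be a generically finite, surjective morphism of projective varieties over $k$, and let $Z\subsetneq J^1_r(Y_{\mathrm{reg}})$ be closed. At almost all times, every lift of $\gamma_j$ to $Y$ sends a general $r$-jet of $\Gamma'$ into $J^1_r(Y_{\mathrm{reg}})\setminus Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conclusion of Lemma~\ref{lem:window} is that a certain constructible set is empty, so it persists under specialization. The stable set in that lemma lies in $W_i$ for large $i$, and so contains none of the base points of the $f^j(\xi)$. Dividing the times into blocks of length $R$, we find that $f^j(\xi)\in Z$ for at most $\eta(\ell+1)+R$ of them. Since $\eta$ was arbitrary, this is (1).

For (2), let $Z'\subseteq J^1_r$ be the closure of $\pi(Z)$, together with all jets based on the image of the singular locus of $Y$. This is a proper subset for reasons of dimension. By (1), at almost all times $\gamma_j$ sends some jet of $\Gamma$, and hence a general one, outside $Z'$. As $\Gamma'\to\Gamma$ is separable, a general jet of $\Gamma'$ maps to a general jet of $\Gamma$.
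\end{proof}

In particular, at almost all times no lift lies in a given proper closed subset of $Y$.

For a Weil divisor $D$ on $\tilde V_j$, put $|D|_j=(D\cdot H^{n-1})/\deg V_j$, and let $\kappa_j=-|K_{\tilde V_j}|_j$. If $g:\tilde V_{j-t}\to\tilde V_j$ is induced by $f^t$, then $g^*H=d^tH$, and the projection formula gives
\begin{equation}\label{eq:projection}
|g^*D|_{j-t}=d^t|D|_j,\qquad |g_*D'|_j=\frac{\deg g}{d^t}|D'|_{j-t},\qquad\deg\tilde\gamma_j^*D=|D|_j\deg\gamma_j.
\end{equation}

\begin{lemma}\label{lem:canonical}
For every $\eta>0$, we have $\kappa_j\leq\eta$ at almost all times.
\end{lemma}

\begin{proof}
We use the theorem of Miyaoka and Mori \cite{mm}, \cite[Theorem~3.6]{debarre}, which is valid in every characteristic. If $X$ is a projective variety of dimension $n$ with an ample divisor $H$, and $\gamma$ is a curve in its smooth locus with $K_X\cdot\gamma<0$, then each point of $\gamma$ lies on a rational curve of degree at most $2n(H\cdot\gamma)/(-K_X\cdot\gamma)$. So if $\kappa_j>\eta$, each point of $\gamma_j(\Gamma)$ lies on a curve in $V_j$ of degree at most $2N/\eta$.

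The integral curves $\Lambda\subseteq\PP^N$ of degree at most $2N/\eta$ are parametrized by a scheme of finite type over $\ZZ$. Let $r$ exceed its dimension. Let $Z\subseteq J^n_r$ be the constructible set of immersive jets whose image contains the $r$th infinitesimal neighbourhood of the base point in some such $\Lambda$.

This set is not dense over $k$. Indeed, fix a base point, with maximal ideal $\mathfrak{m}$. The elements of $\mathfrak{m}/\mathfrak{m}^{r+1}$ vanishing on the neighbourhood in a given $\Lambda$ form a subspace of codimension at least $r$, so a general element $h$ vanishes on none of these neighbourhoods. Since $n<N$, a general jet lies in $\{h=0\}$ for such an $h$, and so is not in $Z$.

Now let $\xi$ be the $r$-jet of a local parametrization of $V$ at a point of $\gamma_0(\Gamma)\cap V^\circ$. Then $f^j(\xi)$ parametrizes $V_j$, and so lies in $Z$ whenever $\kappa_j>\eta$. Apply Lemma~\ref{lem:generic} to the closure of $Z$.
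\end{proof}

For $j\geq t$, let $\Gamma_{j, t}\to\Gamma$ be the Galois cover which splits the fibre of $\tilde V_{j-t}\to\tilde V_j$ over the generic point of $\tilde\gamma_j$. The previous lemma implies that this cover has small genus.

\begin{lemma}\label{lem:genus}
For every $t\geq 1$ and $\eta>0$, at almost all times we have
\[\chi(\Gamma_{j, t})\leq\eta\,[\Gamma_{j, t}:\Gamma]\deg\gamma_j.\]
\end{lemma}

\begin{proof}
Let $R_g$ be the ramification divisor of $g:\tilde V_{j-t}\to\tilde V_j$. By \eqref{eq:projection},
\[0\leq|R_g|_{j-t}=d^t\kappa_j-\kappa_{j-t}.\]
A general projection makes $\tilde V_0$ the normalization of a hypersurface of degree $\delta$, so $\kappa_0\geq-\delta$ by adjunction. The displayed inequality, which holds for all $t\leq j$, then gives $\kappa_j\geq-\delta d^{-j}$ at every time. Hence
\[|g_*R_g|_j=(\deg g)(\kappa_j-d^{-t}\kappa_{j-t})\leq d^{Nt}(\kappa_j+\delta d^{-j}).\]
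The cover $\Gamma_{j, t}\to\Gamma$ has degree at most $(d^{Nt})!$, so it is tame. By the choice of $\Gamma$, it is branched only on $\tilde\gamma_j^*(g_*R_g)$. The Riemann--Hurwitz formula and \eqref{eq:projection} give
\[\frac{\chi(\Gamma_{j, t})}{[\Gamma_{j, t}:\Gamma]\deg\gamma_j}\leq\delta d^{-j}+d^{Nt}(\kappa_j+\delta d^{-j}).\]
This is at most $\eta$ at almost all times, by Lemma~\ref{lem:canonical} and because $\log\delta=o(\ell)$.
\end{proof}

Next we bound from below the degree of a fixed function on the lifts of $\gamma_j$. For a function $v$ on $\Gamma'$ we write $h(v)=\deg(v)/[\Gamma':\Gamma]$, which is the usual height over the function field of $\Gamma$.

\begin{lemma}\label{lem:height}
Let $\pi:Y\to\PP^N$ be a finite surjective morphism of varieties over $k$, let $u\in k(Y)$ be non-constant, and let $\theta>0$. There is an $\eta>0$ such that, outside a set of times of upper density at most $\theta$, every lift $y$ of $\gamma_j$ satisfies $h(u\circ y)>\eta\deg\gamma_j$.
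\end{lemma}

\begin{proof}
Let $U\subseteq\AA^N$ be a dense open set over which $\pi$ is \'etale, $u$ is regular, and $du$ does not vanish. The vectors $\pi_*v$ over $U$ with $du(v)=0$ lie in a proper closed subset $Z$ of $J^1_1=T\PP^N$. Let $R$ and $W$ be given by Lemma~\ref{lem:window} for $Z$ and $\theta$. Let $U'$ be the set of $x$ such that $f^t(x)\in U\setminus(W\cup C_f)$ for $0\leq t<R$.

For each $I\subseteq\{0, ..., R-1\}$ with $\#I>\theta R$, consider the finite \'etale cover
\[Y_I=\{(x, (y_t)_{t\in I}):x\in U',\ \pi(y_t)=f^t(x)\}\to U'.\]
The map $(u(y_t))_{t\in I}:Y_I\to\AA^I$ is injective on tangent spaces. Indeed, a non-zero vector in the kernel would project to a non-zero tangent vector $\xi$ with $f^t(\xi)\in Z$ for every $t\in I$. So on each component of $Y_I$, each coordinate of $x$ is a root of a polynomial whose coefficients are polynomials in the $u(y_t)$. After shrinking $U'$, the leading coefficients vanish nowhere. It follows that there is a constant $c$ such that
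\[\deg\gamma_j\leq c\sum_{t\in I}h(u\circ y_t)\]
whenever $\gamma_j$ meets $U'$ and each $y_t$ is a lift of $\gamma_{j+t}$.

Take $\eta<1/(cRd^R)$. If $\gamma_j$ meets $U'$, then the conclusion of the lemma fails for at most $\theta R$ of the times $j, ..., j+R-1$. Since $\gamma_j$ meets $U'$ at almost all times, averaging over $j$ completes the proof.
\end{proof}

Our last ingredient is an upper bound on how often a lift meets the ramification locus. The point is that the coefficient $N+2$ does not depend on the cover.

\begin{lemma}\label{lem:demailly}
Let $\rho:Y\to\PP^N$ be a finite surjective morphism over $k$, with $Y$ a normal variety, and let $\Sigma\subseteq Y$ be the set where $\rho$ is not \'etale. Let $t\geq 0$. There is a constant $c$ such that, at almost all times, every lift $y:\Gamma'\to Y$ of $\gamma_j$ through $f^t\circ\rho$ satisfies
\[\#y^{-1}(\Sigma)\leq(N+2)\deg(\rho\circ y)+c\,\chi(\Gamma').\]
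\end{lemma}

\begin{proof}
For $X$ smooth, let $E_{r, w}(X)$ be the Green--Griffiths bundle of functions on $J^1_r(X)$ which have weight $w$ under rescaling of the parameter. Demailly's theorem \cite[Section~2]{demailly} states that if $X$ is a projective manifold in characteristic $0$, and $F$ is a $\QQ$-divisor with $K_X+F$ ample, then
\[H^0\big(X, E_{r, w}(X)\otimes\Ocal(\lambda F)\big)\neq 0,\qquad\lambda=\frac{w}{r\dim X}\Big(1+\frac12+\cdots+\frac1r\Big),\]
for large $r$ and all sufficiently large and divisible $w$.

Let $X\to Y$ be a projective resolution, and let $H$ be pulled back through $\rho$. The ramification divisor of $X\to\PP^N$ is $R_X\sim K_X+(N+1)H$. Its support contains the preimage of $\Sigma$, since $X\to Y$ is a local isomorphism wherever $X\to\PP^N$ is \'etale, by Zariski's main theorem. Write $H\sim_\QQ L+D$ with $L$ ample and $D$ effective. Apply the theorem to $F=L-K_X$, and let $P$ be a non-zero section.

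By Lemma~\ref{lem:generic}, at almost all times each $y$ lifts to $X$, does not lie in $R_X\cup D$, and has $y^*P\neq 0$. In any characteristic, $E_{r, w}(\Gamma')$ is filtered by total degree in the jet coordinates, with quotients that are sums of line bundles $\Omega_{\Gamma'}^{\otimes b}$ for $0\leq b\leq w$. One of these has a non-zero section after twisting by $\lambda y^*F$, so $\lambda\deg y^*F+w\chi(\Gamma')\geq 0$. Therefore
\[\deg y^*K_X\leq\deg y^*L+\frac{w}{\lambda}\chi(\Gamma')\leq\deg y^*H+\frac{w}{\lambda}\chi(\Gamma'),\]
and the lemma follows from $\#y^{-1}(\Sigma)\leq\deg y^*R_X$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:crux}]
Let $Q$ be given by Lemma~\ref{lem:units}, and choose $m$ with $2^{\epsilon m/2}>Q$. Call a time $j\geq m$ \emph{large} if $f^m:V_{j-m}\to V_j$ has degree greater than $Q$. If $j$ is not large, then fewer than $\epsilon m/2$ of the preceding $m$ steps fail to be birational. Since at least $\epsilon\ell$ steps fail in all, there are at least $\epsilon\ell/2-2m$ large times.

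Over the complement of the branch locus of $f^m$, the tuples of $Q+1$ distinct points in a common fibre of $f^m$ form a finite \'etale cover. Let $Y$ run over the normalizations of $\PP^N$ in its finitely many components. Each has projections $\pi_0, ..., \pi_Q$, and Lemma~\ref{lem:units} provides it with a set $\Mcal$ and functions $w_1, ..., w_q$. We take lifts to $Y$ through $f^m\circ\pi_0$. By Lemma~\ref{lem:height} there is an $\eta>0$ such that, outside a set of times of upper density at most $\epsilon/4$, every lift $y$ of $\gamma_j$ to any $Y$ satisfies
\begin{equation}\label{eq:lower}h(w_1\circ y)>\eta\deg\gamma_j.\end{equation}
Having fixed $\eta$, choose $m'$ so that for each $Y$ we have
\begin{equation}\label{eq:choice}\binom{q}{2}(N+2)\,\#\Mcal\,d^{-m'}<\frac{\eta}{2}.\end{equation}

For each $M\in\Mcal$, fix an index $a$ as in part (2) of Lemma~\ref{lem:units}. Let $Y'$ run over the normalized components of the fibre product of $\pi_a:Y\to\PP^N$ and $f^{m'}:\PP^N\to\PP^N$, with second projection $\rho:Y'\to\PP^N$. Since $Y$ is normal, the preimage of $M$ in $Y'$ is a union of prime divisors $M'$. The composition $Y'\to Y\to\PP^N$ through $\pi_a$, which equals $f^{m'}\circ\rho$, is ramified along each $M'$. But $f^{m'}$ is unramified along $\rho(M')$, because $\pi_a(M)$ is not post-critical. So $\rho$ is ramified along $M'$. The whole preimage of $M$ thus lies in the set where $\rho$ is not \'etale.

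Now let $j$ be a large time at which \eqref{eq:lower} holds. We are free to discard finitely many further sets of times of density zero. In particular, we assume that $j\geq m+m'$ and that $\gamma_j$ does not lie in the branch locus of $f^{m+m'}$. Put
\[\Gamma'=\Gamma_{j, m+m'}\qquad\text{and}\qquad T=[\Gamma':\Gamma]\deg\gamma_j.\]
Choose $Q+1$ distinct points in the fibre of $\tilde V_{j-m}\to\tilde V_j$ over the generic point of $\tilde\gamma_j$. They define a lift $y:\Gamma'\to Y$ for some $Y$. Each of these points has a preimage in $\tilde V_{j-m-m'}$ which is also rational over $\Gamma'$. So for each $M\in\Mcal$, the map $y$ lifts further to a map $y':\Gamma'\to Y'$, for one of the $Y'$ attached to $M$, with $\deg(\rho\circ y')=d^{-m-m'}T$.

Let $S\subseteq\Gamma'$ be the set of points which $y$ sends to a divisor in $\Mcal$. Applying Lemma~\ref{lem:demailly} to the finitely many $Y'$ gives a constant $c$ with
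\begin{equation}\label{eq:few}\#S\leq\#\Mcal\left((N+2)d^{-m'}T+c\,\chi(\Gamma')\right).\end{equation}

We finish with the Wronskian argument of Brownawell--Masser and Voloch \cite{brma, voloch}. The functions $w_1, ..., w_q$ are linearly independent in characteristic $0$, so their Wronskian is a non-zero rational function on $J^1_{q}(Y_{\mathrm{reg}})$. By Lemma~\ref{lem:generic} we may assume that the functions $v_b=w_b\circ y$ have non-zero Wronskian $\omega$, which is a rational section of $\Omega_{\Gamma'}^{\otimes\binom q2}$. Put $v_0=-1$, so that $v_0+\cdots+v_q=0$. Up to sign, $\omega$ is the Wronskian of any $q$ of these functions, all of which are units outside $S$. So $\omega$ is regular outside $S$. At a point of $S$, omitting a function of least order gives
\[\ord\omega\geq\sum_{b=0}^q\ord v_b-\min_{0\leq b\leq q}\ord v_b-\binom q2.\]
Summing over $\Gamma'$, and then using \eqref{eq:choice} and \eqref{eq:few}, we obtain
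\[\deg v_1\leq\binom q2\big(\chi(\Gamma')+\#S\big)\leq\frac\eta2T+c'\chi(\Gamma')\]
for a constant $c'$. By Lemma~\ref{lem:genus} we may assume that $c'\chi(\Gamma')\leq\eta T/2$. Then $h(w_1\circ y)\leq\eta\deg\gamma_j$, contradicting \eqref{eq:lower}. The times we have discarded have upper density at most $\epsilon/4$, so a suitable large time exists once $i$ is large, and the proof is complete.
\end{proof}

\section{Uniform bounds}\label{sec:uniform}

It remains to deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{th:families}]
We may assume that $\epsilon\leq 1/2$. Apply Lemma~\ref{lem:crux} with $\epsilon/(2N)$, and call the resulting stable set $W'$. The closed sets $f^t(W')$ decrease, and so are constant from some $t$ on. Fix this $t$, and let $W$ be the union of the positive-dimensional components of $f^t(W')$. After replacing $a$ by a multiple, for every specialization under consideration we have $f_s(W_s)=W_s$, the components of $W_s$ have dimension strictly between $0$ and $N$, and $f_s^t(W'_s)\setminus W_s$ is finite. Then $f_s$ permutes the components of $W_s$, so $W_s\subseteq\Per(f_s)$.

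If $f_s^\ell(V)\not\subseteq W_s$, then $f_s^{\ell-t}(V)\not\subseteq W'_s$. After enlarging $c$, it follows that at most $\epsilon\ell/(2N)+t\leq\epsilon\ell/N$ of the first $\ell$ steps fail to be birational. Each has degree at most $d^N$, so
\[\deg f_s^\ell(V)=\frac{d^{n\ell}\deg V}{\deg(f_s^\ell|_V)}\geq d^{(n-\epsilon)\ell}\deg V.\]
This is (2). Taking $\ell$ to be a large multiple of the period shows that every periodic $V$ with $0<\dim V<N$ lies in $W_s$, which gives (1).
\end{proof}

For hypersurfaces, this also bounds the time taken to reach a cycle.

\begin{lemma}\label{lem:tail}
In Theorem~\ref{th:families}, take $\epsilon=1/2$. There is a constant $c_1$ such that whenever $s(a)\neq 0$, and $V$ is a preperiodic irreducible hypersurface for $f_s$, the hypersurface $f_s^\ell(V)$ is a component of $W_s$ for all $\ell\geq c_1(1+\log\deg V)$.
\end{lemma}

\begin{proof}
The fibres $W_s$ have degree at most some constant $b$. The orbit of $V$ eventually enters $W_s$, and then stays there. If $V\not\subseteq W_s$, let $\ell$ be the last integer with $f_s^\ell(V)\not\subseteq W_s$. Then $f_s^\ell(V)$ lies in the preimage of a hypersurface of degree at most $b$, and so has degree at most $db$. By Theorem~\ref{th:families}, either $\ell<c(1+\log\deg V)$ or $d^{\ell/2}\leq db$.
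\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:periodic} and~\ref{th:pcf}]
We will take $B\geq d$, so that every map in question is a geometric point of $\homspace$. The two alternatives of Theorem~\ref{th:periodic} exclude one another, and both theorems remain true if $B$ is increased. By Noetherian induction, it suffices to show that each irreducible closed set $T\subseteq\homspace$ has a dense open subset on which they hold for some $B$.

If the generic point of $T$ has characteristic $p$, take $B\geq p$, and there is nothing to prove. If the generic member of $T$ is fibred, then by Lemma~\ref{lem:closed} all members are fibred in a fixed degree, and Lemma~\ref{lem:dense} applies. If the generic member is PCF, then by Lemma~\ref{lem:closed} all members are PCF with $\deg P_f$ bounded.

In the remaining case, apply Theorem~\ref{th:families} and Lemma~\ref{lem:tail} to the coordinate ring of an affine open subset of $T$. Where $a\neq 0$, the set $\Per(f_s)=W_s$ is a proper closed set of degree at most some constant $b$. Let $\ell=\lceil c_1(1+\log\delta)\rceil$. Every preperiodic irreducible hypersurface of degree at most $\delta$ is a component of the preimage under $f_s^\ell$ of the codimension-one part of $W_s$. There are at most $bd^\ell$ such components, and $bd^\ell\leq(2\delta)^B$ for a suitable $B$ independent of $\delta$.

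Finally, suppose that such an $f_s$ is PCF. The components of $C_{f_s}$ have degree at most $(N+1)(d-1)$, so by Lemma~\ref{lem:tail} there is an $\ell$ independent of $s$ with
\[P_{f_s}\subseteq W_s\cup f_s(C_{f_s})\cup\cdots\cup f_s^\ell(C_{f_s}).\]
The right-hand side has bounded degree.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lifting}]
By Lemma~\ref{lem:closed}, the PCF maps with $\deg P_f\leq B$ form a closed subset of $\homspace$. It has finitely many irreducible components, so for large $p$ each of its points in characteristic $p$ lies on a component whose generic point has characteristic $0$. By Theorem~\ref{th:pcf}, this subset contains all of the maps in question.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:primes}]
Apply Theorem~\ref{th:families} with $A$ a ring of $S$-integers over which $f$ is a morphism. Part (1) holds both for the inclusion $A\subseteq\overline{\QQ}$ and for reduction modulo all but finitely many primes, which gives the claim about $\Per$. If a hypersurface $V$ is preperiodic modulo infinitely many primes, then Lemma~\ref{lem:tail} gives a single $\ell$ such that $f^\ell(V)\subseteq W$ modulo infinitely many primes. The same inclusion then holds in characteristic $0$, and so $V$ is preperiodic. Taking $V=C_f$ shows that only finitely many reductions are PCF.
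\end{proof}

\end{document}
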